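\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{claim}[lemma]{Claim}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{property}{Property}
\newmdtheoremenv{result}{Result}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\II}{\mathbb{I}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\score}{\operatorname{score}}
\newcommand{\err}{\operatorname{err}}

\title{$\Theta(\log\log n)$ Rounds for Approximate Matching and Vertex Cover\\ in the Broadcast Congested Clique}
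\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the broadcast congested clique, each vertex of an $n$-vertex graph sees only its own edges and, in every round, writes $O(\log n)$ bits on a board that all vertices read. Approximating maximum matching in this model is known to need $\Omega(\log\log n)$ rounds, while the known protocols take nearly $\log n$ rounds. We prove that $\Theta(\log\log n)$ is the right answer, for matching and also for vertex cover. A $(1+\eps)$-approximate matching and a $(2+\eps)$-approximate vertex cover can be found in $O(\log\log n)$ rounds, and neither problem has a $\mathrm{polylog}(n)$-approximation in $o(\log\log n)$ rounds. With $b$-bit messages, for any $\log n\le b\le n$, the round complexity is $\Theta(1+\log\frac{\log n}{\log b})$.

\medskip
The lower bound carries the \textbf{hierarchical embedding} technique of Assadi, Konrad, Naidu and Sundaresan from graph streams to this model. The upper bound shows that the polynomial loss per level in such hierarchies cannot be avoided. Its main step is \textbf{learning a sampled subgraph from outside}: the vertices of a random sample cannot afford to publish the edges among them, but three random names from every vertex estimate the square and the cube of the sample's adjacency matrix, and these two powers determine the matrix in cut norm.
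\end{abstract}

\tableofcontents

\section{Introduction}

In the \emph{broadcast congested clique}, also called multi-round \emph{distributed sketching}, there is one player for each vertex of an $n$-vertex graph $G$, and each player knows the edges at its vertex. In every round, all players simultaneously write a short message on a shared board. The usual message length, or \emph{bandwidth}, is $O(\log n)$ or $\mathrm{polylog}(n)$ bits~\cite{DKO14,AKO20,AKZ22}. The model is surprisingly strong: one round of $\mathrm{polylog}(n)$-bit messages reveals a spanning forest~\cite{AGM12}.

We study \emph{approximate maximum matching} and \emph{approximate minimum vertex cover}. Both can be $2$-approximated in $O(\log n)$ rounds by the algorithm of Israeli and Itai~\cite{II86}. Later algorithms for related models~\cite{DNO14,BCS17,BCGS17,Dav26} save only powers of $\log\log n$, and to our knowledge no $(\log n)^{1-\Omega(1)}$-round protocol was known here for either problem. In the other direction, Assadi, Kol and Zhang~\cite{AKZ22} proved that $r$-round protocols for approximate matching need bandwidth $\Omega(n^{1/20^{r+1}})$, and hence that $\Omega(\log\log n)$ rounds are needed. We know of no multi-round lower bound for vertex cover.

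We close this exponential gap. Our first result is a faster protocol.

\begin{result}[Formalized in Theorems~\ref{thm:upper} and~\ref{thm:eps}]\label{res:upper}
For every constant $\eps>0$, there is a randomized $O(\log\log n)$-round protocol with $O(\log n)$-bit messages that finds a $(1+\eps)$-approximate maximum matching and a $(2+\eps)$-approximate minimum vertex cover in general graphs.
\end{result}

Our second result is a \textbf{rounds vs bandwidth tradeoff} for both problems.

\begin{result}[Formalized in Theorem~\ref{thm:lower}]\label{res:lower}
Any $r$-round protocol that $\alpha$-approximates minimum vertex cover or maximum matching needs bandwidth $\Omega\big(n^{1/3^r}/(r^3\alpha^4)\big)$, even on bipartite graphs.
\end{result}

For matching, Result~\ref{res:lower} improves the base in the exponent of~\cite{AKZ22} from $20$ to $3$. Result~\ref{res:upper} extends to larger bandwidths, and together the two results determine the number of rounds up to a constant factor for every bandwidth from $\log n$ to $n$ (Corollary~\ref{cor:tight}).

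Two limitations should be noted. The protocol uses exponential local computation, as the model permits. It also does not produce a \emph{maximal} matching, and we do not settle that problem.

\subsection{Our Techniques}

Our starting point is the \textbf{hierarchical embedding} technique, which Assadi, Konrad, Naidu and Sundaresan~\cite{AKNS24} introduced for maximal independent set in graph streams. It places many small $(r-1)$-round instances on an outer graph so that all the \emph{special} ones must be solved, although the first speakers cannot tell which these are. The graph problem is then replaced by a predicate on the innermost instances, and rounds are removed by direct-sum arguments.

We follow this plan, using as the outer graph the principal and fooling blocks of~\cite{ANRW15,AKO20,AKZ22}. Since the predicate does not mention the graph problem, one proof covers both matching and vertex cover. The difficulty specific to this model is that every edge is known to two players. We handle it with a short entropy identity (Claim~\ref{clm:step1}).

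Each level of such a hierarchy is polynomially larger than the one below, so there is room for only $\log\log n$ levels. The protocol comes from asking why the levels cannot be packed more tightly. The answer is that closely spaced levels are visible in the numbers of short walks between sampled vertices. We turn this into a procedure that lowers the maximum degree of \emph{any} graph from $\Delta$ to $\Delta^{1-\Omega(1)}$ in $O(1)$ rounds.

\subsection{More Context and Related Work}

\subsubsection*{One-sided and two-sided markets}
Dobzinski, Nisan and Oren~\cite{DNO14} studied bipartite matching when only one side, the bidders, can speak. Alon, Nisan, Raz and Weinstein~\cite{ANRW15} proved an $\Omega(\log\log n)$-round lower bound in that setting, and Braverman and Oshman~\cite{BO17} raised it to $\Omega(\log n/\log\log n)$. Our model is the two-sided version, in which items speak as well. Result~\ref{res:upper} shows that this makes an exponential difference.

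\subsubsection*{Other $O(\log\log n)$-round algorithms}
Approximate matching takes $O(\log\log n)$ rounds of massively parallel computation~\cite{GGKMR18,ABBMS19} (following~\cite{CLMMOS18}) and $O(\log\log n)$ passes over a dynamic stream~\cite{ABKNS25}. These algorithms sample vertices and collect the induced subgraph on the sample. We borrow the idea of working on a sample. Collecting its edges, however, requires single vertices to send polynomially many bits, which our model forbids. The board is essential to Result~\ref{res:upper}: in the LOCAL model, both problems need $\Omega(\sqrt{\log n/\log\log n})$ rounds~\cite{KMW16}.

\subsubsection*{Hierarchical lower bounds}
The technique of~\cite{AKNS24} grew out of a two-pass lower bound of Konrad and Naidu~\cite{KN24}. Related constructions have since been used for matching in dynamic streams~\cite{ABKNS25} and insertion-only streams~\cite{LNNS26}, and for triangle detection in CONGEST~\cite{AS25}.

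\subsubsection*{Tools from elsewhere}
Approximation in cut norm is due to Frieze and Kannan~\cite{FK99}, and its behavior under vertex sampling was studied for dense graphs in~\cite{AVKK03}. Common neighborhoods have long been used to compute regular partitions~\cite{ADLRY94}. Our covering argument is Maurey's empirical method~\cite{Pis81}. The equation that our protocol solves is a form of matrix scaling, related to proportional allocation~\cite{AZM18}. The step from a constant ratio to $1+\eps$ is McGregor's~\cite{McG05}.

\subsection*{\emph{A note on the presentation}}
The upper bound (Sections~\ref{sec:learn} and~\ref{sec:protocol}) and the lower bound (Sections~\ref{sec:dist} and~\ref{sec:analysis}) can be read independently. Apart from Brouwer's fixed point theorem and the textbook facts in Appendix~\ref{app:facts}, all proofs are included. Constants are not optimized.

\section{Technical Overview}

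This section is informal, and no proof depends on it.

\subsection{The Lower Bound: A Hierarchy of Hidden Pairs}

The innermost instance, a \emph{leaf}, is a pair of vertices that is an edge with small probability. A good vertex cover must touch every leaf that is an edge and few of the others. A good matching must contain many leaves that are edges. Either output is therefore correlated with the presence of a random leaf, and we show that the board is not.

To add a level, we take many independent instances and hide the true neighborhood of each vertex among decoy neighborhoods. The decoys point into a small set of \emph{fooling} vertices, which is cheap to cover. In the first round, a vertex does not know which neighborhood is the true one, so it says little about it. The fooling vertices know who they are, but together they send less than one bit per instance. Thus a typical instance gains nothing from the first round.

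The information revealed about an instance is a sum over all its vertices. To make this sum small, the number of decoys must exceed the size of the instance. This is the source of the polynomial growth.

\subsection{An ``Ideal'' Protocol}

Suppose all degrees are at most $\Delta$, and let $D=\Delta^{1-c}$ for a small constant $c$. Consider numbers $z_v\in[0,1]$ satisfying
\begin{equation}\label{eq:ideal}
z_u=\frac{1}{1+\frac1D\sum_{v\in N(u)}z_v}\qquad\text{for every vertex }u .
\end{equation}
The weights $z_uz_v/D$ form a fractional matching that puts weight $1-z_u$ on $u$. This matching pays for the removal of all vertices with $z_u<1/2$, after which all degrees are at most $2D$. So it is enough to solve~\eqref{eq:ideal} approximately in $O(1)$ rounds.

Ideally, we would sample a set $T$ of vertices at rate $\Delta^{-c'}$, publish $G[T]$, and solve the equation there. Every other vertex would then compute its value from its edges to $T$. But a vertex of $T$ has about $\Delta^{1-c'}$ neighbors in $T$ and can name only $O(1)$ of them. The vertices outside $T$ have bandwidth to spare, but they see no edge of $G[T]$.

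\subsection{The Actual Protocol: Learning $G[T]$ from Outside}

The outside vertices do see \emph{walks} between vertices of $T$. If each vertex names two random neighbors in $T$, the board holds a sample of the walks of length two with both ends in $T$. If each vertex also names a random neighbor anywhere, the board holds a sample of such walks of length three. There are far more samples than vertices in $T$, so we can estimate the number of walks between any two subsets of $T$.

Since $T$ is random, these walks are distributed almost like walks that stay inside $T$. We thus learn $B^2$ and $B^3$ approximately, where $B$ is the adjacency matrix of $G[T]$. A symmetric matrix is determined by its square and its cube, and Lemma~\ref{lem:root} gives a stable version of this fact in cut norm.

The players solve~\eqref{eq:ideal} on any graph that fits the estimates. We never need this solution to be close to the true one. We only show that it nearly satisfies the true equation, which takes one application of a Lipschitz bound, so errors do not accumulate.

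\section{Preliminaries}

\paragraph{Notation.} Logarithms are in base two. We write $N(v)$ for the neighborhood of $v$, and $\mu(G)$ for the size of a maximum matching. A \emph{fractional matching} $x$ gives nonnegative weights to the edges, with total weight at most one at each vertex; $|x|$ is the sum of the weights. Entropy and mutual information, in bits, are $\HH$ and $\II$.

\paragraph{The model.} Players know $n$, their own names in $[n]$, and the names of their neighbors. In a protocol with bandwidth $b$, each player writes a $b$-bit string in each round, depending on its input, the earlier rounds, and randomness. The output is a function of the board and the public randomness. (If each vertex is only asked for its own part of the output, one more round publishes it.) Our protocols use only private randomness, and our lower bound allows public randomness too.

A quantity is \emph{public} if it is determined by the board. When $b\ge\log n$, a message of $O(\log n)$ bits takes $O(1)$ rounds. In the upper bound we assume that $n$ exceeds an absolute constant, since otherwise the whole graph can be published.

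\section{Learning a Sampled Subgraph from Outside}\label{sec:learn}

Fix a public number $\Delta$ with $\log^3 n\le\Delta\le n$, and set
\[
\kappa:=\Delta^{1/400},\qquad \delta:=\kappa^{-20}=\Delta^{-1/20},\qquad p:=\delta^3 .
\]
Since $n$ is large, $\delta$ is smaller than any fixed constant. Let $H$ be a public set of $h$ vertices such that $G[H]$ has maximum degree at most $\Delta$. Let $A$ be the adjacency matrix of $G[H]$ divided by $\Delta$. Its row and column sums are at most one. Given public numbers $a_v\ge0$, define
\[
\varphi_v(t):=\frac{1}{1+a_v+\kappa\max(t,0)} .
\]
Each $\varphi_v$ is $\kappa$-Lipschitz with values in $[0,1]$. We write $\varphi$ for the map that applies $\varphi_v$ to coordinate $v$.

\begin{proposition}\label{prop:solve}
In $O(1)$ rounds with $O(\log n)$-bit messages, the players can publish a vector $z\in[0,1]^H$, whose entries are multiples of $1/n$, such that
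\[
\E\,\|z-\varphi(Az)\|_1\le 20\kappa^{-3}h .
\]
\end{proposition}

If $h\le\sqrt\Delta$, let $z_v$ be $\varphi_v(0)$ rounded down. The error in each coordinate is at most $1/n+\kappa h/\Delta\le\kappa^{-3}$. For the rest of the section, assume $h>\sqrt\Delta=\delta^{-10}$.

For a set $T\subseteq H$, let $S$ be the diagonal matrix with $S_v=1/p$ for $v\in T$ and $S_v=0$ otherwise. We extend vectors in $\mathbb R^T$ by zero to $H$ and to a dummy symbol $\bot$. For $y,y'\in\mathbb R^T$, put
\[
\ip{y}{y'}:=\frac1{ph}\sum_{v\in T}y_vy'_v,\qquad \hat y:=ASy\in\mathbb R^H .
\]
The \emph{matrix of} a graph on $T$ is its adjacency matrix divided by $p\Delta$. Let $B$ be the matrix of $G[T]$. Then $By$ is the restriction of $\hat y$ to $T$.

\begin{mdframed}
\textbf{The protocol for Proposition~\ref{prop:solve}.}
\begin{enumerate}
\item Each $v\in H$ joins $T$ independently with probability $p$, and announces whether it did.
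\item Each $v\in H$ announces three independent random names $f(v),f'(v),g(v)$. Each neighbor in $T$ is chosen as $f(v)$ with probability $1/(2p\Delta)$, and likewise for $f'(v)$. Each neighbor in $H$ is chosen as $g(v)$ with probability $1/\Delta$. The remaining probability goes to $\bot$. (If $v$ has more than $2p\Delta$ neighbors in $T$, it announces only $\bot$.) With $f'(\bot):=\bot$, define
\[
Q_2(y,y'):=4\sum_{v\in H}y_{f(v)}\,y'_{f'(v)},\qquad Q_3(y,y'):=4\sum_{v\in H}y_{f(v)}\,y'_{f'(g(v))}.
\]
\item Among all graphs on $T$ of maximum degree at most $2p\Delta$, the players find one whose matrix $B'$ minimizes
\[
\err(B'):=\max_{j\in\{2,3\}}\ \max_{y,y'\in[-1,1]^T}\big|\ip{y}{B'^{\,j}y'}-Q_j(y,y')/h\big| .
\]
They then find $\tilde z\in[0,1]^T$ with $\tilde z_v=\varphi_v((B'\tilde z)_v)$ for all $v\in T$. Both choices follow a fixed rule, so they are public.
\item Each $v\in H$ announces $\varphi_v((AS\tilde z)_v)$, rounded down to a multiple of $1/n$.
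\end{enumerate}
\end{mdframed}

The vector $\tilde z$ exists by Brouwer's theorem. Step 4 is possible because $v$ knows its edges to $T$.

Call $T$ \textbf{balanced} if $|T|\le2ph$ and every vertex of $H$ has at most $2p\Delta$ neighbors in $T$. By Fact~\ref{fact:conc}, this fails with probability at most $e^{-ph/3}+ne^{-p\Delta/3}\le\delta$, because $ph\ge\delta^{-7}$ and $p\Delta=\Delta^{0.85}\ge\log^{2.5}n$.

\subsection{The Sample Represents the Graph}

We need sums over $T$ to approximate sums over $H$ even when the summands depend on $T$. We therefore prove a bound that is uniform over the following class.

\begin{definition}
Let $\UU$ be the set of $u\in\mathbb R^H$ such that $\|u\|_\infty\le1/p$, $\|u\|_1\le2h$, and every entry of $A|u|$ is at most $2$. Here $|u|$ is the entrywise absolute value.
\end{definition}

The class $\UU$ does not depend on $T$. It contains every $y\in[-1,1]^H$. When $T$ is balanced, it also contains $Sy$ for every such $y$.

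\begin{lemma}\label{lem:sample}
Fix $L$-Lipschitz functions $\psi_v:\mathbb R\to[-1,1]$ for $v\in H$. With probability at least $1-\delta$ over $T$, all $u,u'\in\UU$ satisfy
\[
\Big|\sum_{v\in H}(S_v-1)\,(Au)_v\,\psi_v\big((Au')_v\big)\Big|\le(2+2L)\,\delta h .
\]
\end{lemma}

\begin{proof}
Let $q:=\delta^9$, and let $\mathcal N$ be the set of vectors in $\{0,\pm1/q\}^H$ with at most $6qh$ nonzero entries. Then $|\mathcal N|\le(2e/(6q))^{6qh}\le(1/q)^{6qh}$.

We first show that every $u\in\UU$ has some $\bar u\in\mathcal N$ with $\|Au-A\bar u\|_1\le p\delta h$. Independently for each $j$, let $\bar u_j=\operatorname{sign}(u_j)/q$ with probability $q|u_j|\le1$, and let $\bar u_j=0$ otherwise. Then $\E\bar u=u$, and the expected number of nonzero entries is at most $2qh$. Also,
\[
\operatorname{Var}\big((A\bar u)_v\big)\le\sum_jA_{vj}^2\frac{|u_j|}{q}\le\frac{2}{q\Delta}=2\delta^{11},
\]
so $\E\|Au-A\bar u\|_1\le\sqrt2\,\delta^{5.5}h\le p\delta h/3$. By Markov's inequality, each of the two requirements on $\bar u$ fails with probability at most $1/3$. Hence a suitable $\bar u$ exists.

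Next fix $\bar u,\bar u'\in\mathcal N$. Let $F_v$ be the product of $(A\bar u)_v$, truncated to $[-2,2]$, and $\psi_v((A\bar u')_v)$. The terms $(S_v-1)F_v$ are independent, have mean zero, and lie in intervals of length at most $2/p$. By Hoeffding's inequality, their sum exceeds $\delta h$ in absolute value with probability at most $2e^{-\delta^8h/2}$. Since $\ln|\mathcal N|^2\le108\,\delta^9\ln(1/\delta)\,h$, the probability that this happens for some pair is at most $2e^{-\delta^8h/4}\le\delta$.

Finally, take $u,u'\in\UU$ and their approximations $\bar u,\bar u'$. As $|(Au)_v|\le2$,
\[
\big|(Au)_v\psi_v((Au')_v)-F_v\big|\le|(Au-A\bar u)_v|+2L\,|(Au'-A\bar u')_v| .
\]
Since $|S_v-1|\le1/p$, replacing each summand by $F_v$ changes the sum by at most $(1+2L)\delta h$.
\end{proof}

We apply the lemma twice: once with $\psi_v(t)$ equal to $t/2$ truncated to $[-1,1]$, and once with $\psi_v=\varphi_v$. With probability at least $1-2\delta$, all $u,u'\in\UU$ satisfy
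\begin{align}
\Big|\sum_v(S_v-1)(Au)_v(Au')_v\Big|&\le6\delta h,\label{eq:lin}\\
\Big|\sum_v(S_v-1)(Au)_v\,\varphi_v((Au')_v)\Big|&\le4\kappa\delta h.\label{eq:nonlin}
\end{align}

\subsection{The Messages Estimate the Square and the Cube}

\begin{lemma}\label{lem:powers}
Suppose $T$ is balanced and satisfies~\eqref{eq:lin}. Then $\err(B)\le26\delta$ with probability at least $1-\delta$ over $f,f',g$.
\end{lemma}

\begin{proof}
We first compare $Q_2$ and $Q_3$ with walks in $G[H]$. Fix $y,y'\in\{-1,1\}^T$. We have $\E[2y_{f(v)}]=\hat y_v$ and $|\hat y_v|\le2$, and similarly for $y'$. Hence $Q_2(y,y')$ is a sum of $h$ independent terms in $[-4,4]$, with mean $\hat y^\top\hat y'$.

For $Q_3$, put $\zeta_v:=2y'_{f'(v)}$. Conditioned on $f'$, the value $Q_3(y,y')$ is a sum of $h$ independent terms in $[-4,4]$, with mean $\hat y^\top A\zeta=\sum_v\zeta_v(A\hat y)_v$. This mean is itself a sum of $h$ independent terms in $[-4,4]$, and its expectation is $\hat y^\top A\hat y'$.

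Each of these three sums deviates from its mean by more than $\delta h$ with probability at most $2e^{-\delta^2h/32}$. There are at most $4^{2ph}\le e^{3\delta^3h}$ pairs $y,y'$. So, with probability at least $1-\delta$, all pairs satisfy
\begin{equation}\label{eq:walks}
|Q_2(y,y')-\hat y^\top\hat y'|\le\delta h,\qquad |Q_3(y,y')-\hat y^\top A\hat y'|\le2\delta h .
\end{equation}
By bilinearity, \eqref{eq:walks} extends to all $y,y'\in[-1,1]^T$.

We now compare walks in $G[H]$ with walks in $G[T]$. We have $h\ip{y}{B^2y'}=\sum_vS_v\hat y_v\hat y'_v$. By~\eqref{eq:lin} with $u=Sy$ and $u'=Sy'$, this is within $6\delta h$ of $\hat y^\top\hat y'$. Similarly,
\[
h\ip{y}{B^3y'}=\sum_vS_v\,\hat y_v\,(AS\hat y')_v .
\]
By~\eqref{eq:lin} with $u=Sy$ and $u'=S\hat y'/2$, this is within $12\delta h$ of
\[
\sum_v\hat y_v(AS\hat y')_v=\sum_vS_v\,\hat y'_v\,(A\hat y)_v .
\]
By~\eqref{eq:lin} with $u=Sy'$ and $u'=\hat y/2$, the last sum is within $12\delta h$ of $\hat y^\top A\hat y'$. Adding the errors in~\eqref{eq:walks} gives $7\delta$ for $j=2$ and $26\delta$ for $j=3$.
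\end{proof}

\subsection{The Square and the Cube Determine the Matrix}

\begin{lemma}\label{lem:root}
Suppose $|T|\le2ph$. Let $B,B'$ be symmetric nonnegative matrices on $T$ with row sums at most $2$, such that
\[
|\ip{y}{(B^j-B'^{\,j})y'}|\le\eta\qquad\text{for }j\in\{2,3\}\text{ and all }y,y'\in[-1,1]^T .
\]
Then every $y\in[-1,1]^T$ satisfies $\ip{\mathbf 1}{|(B-B')y|}\le5\eta^{1/4}$.
\end{lemma}

\begin{proof}
Let $\|\cdot\|$ be the norm of $\ip{\cdot}{\cdot}$, so that $\|y\|\le\|\mathbf 1\|\le\sqrt2$. Put $d:=(B-B')y$. Then $\|d\|_\infty\le4$ and $\|B'y\|_\infty\le2$. Therefore
\[
\|Bd\|^2=\ip{d}{B^2d}=\ip{d}{(B^3-B'^3)y}+\ip{d}{(B'^2-B^2)B'y}\le4\eta+8\eta .
\]
Exchanging $B$ and $B'$ gives $\|B'd\|^2\le12\eta$. By symmetry of the matrices and Cauchy--Schwarz,
\[
\|d\|^2=\ip{Bd}{y}-\ip{B'd}{y}\le2\sqrt{24\eta}\le10\sqrt\eta .
\]
Finally, $\ip{\mathbf 1}{|d|}\le\sqrt2\,\|d\|\le5\eta^{1/4}$.
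\end{proof}

\subsection{Proof of Proposition~\ref{prop:solve}}

With probability at least $1-4\delta$, the set $T$ is balanced, \eqref{eq:lin} and~\eqref{eq:nonlin} hold, and $\err(B)\le26\delta$. Assume all of this. The graph $G[T]$ is a candidate in Step 3, so $\err(B')\le26\delta$ as well. Lemma~\ref{lem:root} with $\eta=52\delta$ gives
\[
\ip{\mathbf 1}{|(B-B')\tilde z|}\le14\,\delta^{1/4}.
\]

Let $z:=\varphi(AS\tilde z)$ be the vector of Step 4 before rounding. Since $\varphi$ is $\kappa$-Lipschitz in each coordinate,
\[
\|z-\varphi(Az)\|_1\le\kappa\|AS\tilde z-Az\|_1\le\kappa\|AS(\tilde z-z)\|_1+\kappa\|A(S-I)z\|_1 .
\]
For $v\in T$, we have $z_v=\varphi_v((B\tilde z)_v)$ and $\tilde z_v=\varphi_v((B'\tilde z)_v)$. Hence
\[
\|AS(\tilde z-z)\|_1\le\|S(\tilde z-z)\|_1\le\kappa h\,\ip{\mathbf 1}{|(B-B')\tilde z|}\le14\kappa\delta^{1/4}h .
\]
Next, let $y$ be the sign vector of $A(S-I)z$. By~\eqref{eq:nonlin} with $u=y$ and $u'=S\tilde z$,
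\[
\|A(S-I)z\|_1=\sum_v(S_v-1)(Ay)_v\,\varphi_v((AS\tilde z)_v)\le4\kappa\delta h .
\]
Altogether, $\|z-\varphi(Az)\|_1\le18\kappa^2\delta^{1/4}h=18\kappa^{-3}h$.

Rounding adds at most $(1+\kappa)h/n\le\kappa^{-3}h$. The error never exceeds $h$, so the failure event adds at most $4\delta h\le\kappa^{-3}h$ to the expectation. \qed

\section{A Protocol for Matching and Vertex Cover}\label{sec:protocol}

For $\log n\le b\le n$, write
\[
R(n,b):=1+\log\frac{\log n}{\log b}.
\]
The following two theorems formalize Result~\ref{res:upper}.

\begin{theorem}\label{thm:upper}
Let $\eps\in(0,1]$, $\xi\in(0,1/2)$ and $\log n\le b\le n$. There is a protocol with bandwidth $b$ and $O(R(n,b)\log\frac1{\eps\xi})$ rounds that always outputs a vertex cover $C$ and a matching $M$. With probability at least $1-\xi$, they satisfy $|C|\le(2+\eps)|M|$, so that both are $(2+\eps)$-approximate.
\end{theorem}

\begin{theorem}\label{thm:eps}
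For every constant $\eps>0$ and $\log n\le b\le n$, there is a protocol with bandwidth $b$ and $O(R(n,b))$ rounds that outputs a $(1+\eps)$-approximate maximum matching with probability at least $0.99$.
\end{theorem}

\subsection{Reducing the Degree}

We start with a standard rounding step.

\begin{claim}\label{clm:round}
Let $x$ be a fractional matching in which each weight is known to both endpoints. One $O(\log n)$-bit message per vertex publishes a matching $M$ with $\E|M|\ge|x|/6$.
\end{claim}

\begin{proof}
Each vertex $u$ independently makes at most one proposal, choosing $v$ with probability $x_{uv}/6$. Keep the proposal $u\to v$ if $v$ makes no proposal and no third vertex proposes to $u$ or $v$. The kept proposals form a matching. Each of the three obstructions has probability at most $1/6$ and is independent of the choice of $u$. So $u\to v$ is made and kept with probability at least $x_{uv}/12$. Sum over both directions of every edge.
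\end{proof}

\begin{lemma}\label{lem:phase}
Suppose $G$ has maximum degree at most a public number $\Delta\in[\log^3n,n]$. In $O(1)$ rounds with $O(\log n)$-bit messages, the players can publish a vertex set $C$ and a matching $M$ such that $G-C$ always has maximum degree at most $2\Delta^{1-1/400}$, and $\E|C|\le48\,\E|M|$.
\end{lemma}

Let $\kappa=\Delta^{1/400}$ as before, and let $D:=\Delta/\kappa$.

\begin{mdframed}
\textbf{One phase of degree reduction.}
\begin{enumerate}
\item Publish the set $H$ of vertices of degree more than $D$. Then publish $|N(v)\setminus H|$ for each $v\in H$, and set $a_v:=|N(v)\setminus H|/D$.
\item Obtain $z\in[0,1]^H$ from Proposition~\ref{prop:solve}. Set $z_v:=1$ for $v\notin H$.
\item Each $u\in H$ publishes $\sum_{v\in N(u)}z_v$. Define
\[
\lambda_u:=\frac1D\sum_{v\in N(u)}z_v,\qquad z'_u:=\min\Big(z_u,\frac1{1+\lambda_u}\Big),\qquad C:=\{u\in H:z'_u<1/2\}.
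\]
Set $z'_v:=1$ for $v\notin H$.
\item For each edge $uv$ with an endpoint in $H$, let $x_{uv}:=z'_uz'_v/D$ and $x^0_{uv}:=1/\Delta$. Other edges get weight zero. Obtain $M$ by applying Claim~\ref{clm:round} to $\bar x:=(x+x^0)/2$.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Lemma~\ref{lem:phase}]
The sums in Step 3 are multiples of $1/n$, so all messages have $O(\log n)$ bits.

\emph{Degrees.} A vertex outside $H$ has degree at most $D$. A vertex $u\in H\setminus C$ has $\lambda_u\le1$, and each of its neighbors outside $C$ has $z_v\ge1/2$. So $u$ has at most $2D$ such neighbors.

\emph{Feasibility.} The weight of $x$ at $u\in H$ is at most $z'_u\lambda_u\le1$. The weight at $u\notin H$ is at most $\deg(u)/D\le1$. The vector $x^0$ is also a fractional matching, and $|x^0|\ge hD/(2\Delta)=h/(2\kappa)$, where $h=|H|$.

\emph{Size.} For $u\in H$, we have $\varphi_u((Az)_u)=1/(1+\lambda_u)$. Let $\rho_u:=|z_u-1/(1+\lambda_u)|$ and $\rho:=\sum_{u\in H}\rho_u$. Proposition~\ref{prop:solve} gives $\E\rho\le20\kappa^{-3}h$. Note that $z'_u$ is within $\rho_u$ of both $z_u$ and $1/(1+\lambda_u)$.

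Define $\lambda'_u$ like $\lambda_u$, with $z'$ in place of $z$. Then $\lambda'_u\le\lambda_u\le\kappa$ and $\sum_{u\in H}(\lambda_u-\lambda'_u)\le\kappa\rho$. Consequently,
\[
2|x|\ \ge\ \sum_{u\in H}z'_u\lambda'_u\ \ge\ \sum_{u\in H}z'_u\lambda_u-\kappa\rho\ \ge\ \sum_{u\in H}\frac{\lambda_u}{1+\lambda_u}-2\kappa\rho .
\]
Each $u\in C$ has $1/(1+\lambda_u)<1/2+\rho_u$, so the last sum is at least $|C|/2-\rho$. Thus $|C|\le4|x|+6\kappa\rho$. For $\kappa\ge120$, we obtain
\[
\E|C|\le4\,\E|x|+h/\kappa\le4\,\E|x|+2|x^0|\le8\,\E|\bar x|\le48\,\E|M| .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}

We first describe a \emph{basic protocol}. Start with $\Delta=n$. While $\Delta\ge\log^3n$, apply Lemma~\ref{lem:phase} to the remaining graph. After each phase, add its matching to the output matching. Add its set $C$ and its matched vertices to the output cover, and delete them from the graph. Then replace $\Delta$ by $2\Delta^{1-1/400}\le\Delta^{1-1/800}$. The ending depends on $b$.

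\begin{itemize}
\item If $b\ge\log^5n$, stop as soon as $\Delta\le b/\lceil\log n\rceil$. This threshold exceeds both $\sqrt b$ and $\log^3n$, so it is reached in $O(R(n,b))$ phases. Publish the remaining graph, and add a maximal matching of it and the endpoints of that matching.
\item If $b<\log^5n$, then $R(n,b)=\Theta(\log\log n)$. Once $\Delta<\log^3n$, use \emph{halving phases} until $\Delta<1$. In a halving phase, $C$ is the set of vertices of degree more than $\Delta/2$, and we round the weights $1/\Delta$ on the edges that touch $C$. These weights total at least $|C|/4$, so $|C|\le24\,\E|M|$. There are $O(\log\log n)$ phases of each kind.
\end{itemize}

The output is always a vertex cover and a matching. Summing over the phases, the expected size of the cover is at most $50$ times the expected size of the matching. In particular, the expected size of the matching is at least $\mu(G)/50$.

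Now run the basic protocol $k+1$ times, obtaining $(C_1,M_1),\dots,(C_{k+1},M_{k+1})$. Each run uses the subgraph induced by the vertices that earlier runs left unmatched. Let $\mu_i$ be the matching number of this subgraph after $i$ runs. Then $\mu_i\le\mu_{i-1}-|M_i|$, and so $\E\mu_k\le(49/50)^k\mu(G)$.

Output $M:=M_1\cup\dots\cup M_k$ and $C:=V(M)\cup C_{k+1}$. This $C$ is a vertex cover, and $\E|C_{k+1}|\le50\,\E\mu_k$. For a suitable $k=O(\log\frac1{\eps\xi})$, Markov's inequality gives $|C_{k+1}|\le\eps\mu(G)/3\le\eps|C|/3$ with probability at least $1-\xi$. In that case, $|C|\le2|M|/(1-\eps/3)\le(2+\eps)|M|$. \qed

\subsection{Proof of Theorem~\ref{thm:eps}}

We use McGregor's layering argument~\cite{McG05}. A \emph{layered graph} has layers $U_0,\dots,U_j$, with links only between consecutive layers. A \emph{full path} contains one node from each layer. An \emph{oracle call} returns a $3$-approximate maximum matching of the links between given subsets of two consecutive layers.

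\begin{claim}\label{clm:layers}
For each $j\ge1$ and $\beta\in(0,1]$, there is a constant $c(j,\beta)>0$ and a procedure that makes $O_{j,\beta}(1)$ oracle calls and returns disjoint full paths, with the following guarantee for every $\mu>0$. If $|U_i|\le\mu$ for $0<i<j$, and $\beta\mu$ disjoint full paths exist, then it returns at least $c(j,\beta)\mu$ paths.
\end{claim}

\begin{proof}
For $j=1$, one call suffices. For $j>1$, let $t:=\lfloor6/\beta\rfloor+1$ and $\beta':=\beta/(2t)$, and repeat the following $t$ times. Call the oracle on $U_0$ and the remaining nodes of $U_1$, and let $U'\subseteq U_1$ be the set of matched nodes. Run the procedure for $(j-1,\beta')$ on $U',U_2,\dots,U_j$, and extend its paths to $U_0$ along the matching. Then delete $U'$. At the end, return the largest family found.

If $\beta'\mu$ disjoint paths lead from $U'$ to $U_j$ in some iteration, we are done by induction. Otherwise, fix a family of at least $\beta\mu$ disjoint full paths. Each deletion destroys fewer than $\beta'\mu$ of them, so at least $\beta\mu/2$ survive throughout. Then every iteration has $|U'|\ge\beta\mu/6$, and more than $\mu$ nodes of $U_1$ are deleted. This is impossible.
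\end{proof}

Let $\mu=\mu(G)$ and $\eps'=\eps/(1+\eps)$, and suppose the current matching $M$ has size less than $(1-\eps')\mu$. Then there are at least $\eps'\mu$ vertex-disjoint augmenting paths. At least $\eps'\mu/2$ of them contain at most $k:=\lceil2/\eps'\rceil$ edges of $M$.

Choose $j\in\{0,\dots,k\}$ at random. Put each free vertex in $U_0$ or $U_{j+1}$ at random. If $j\ge1$, put each edge of $M$ in a random layer among $U_1,\dots,U_j$, and randomly label its endpoints \emph{entry} and \emph{exit}. A free vertex is its own entry and exit. Link two nodes in consecutive layers if the exit of the first is adjacent to the entry of the second. These choices can be published in $O(1)$ rounds. Disjoint full paths are disjoint augmenting paths.

Each of our short augmenting paths becomes a full path with probability $\Omega_\eps(1)$, and there are at most $\mu$ of them. So, for some $\beta=\beta(\eps)>0$, at least $\beta\mu$ become full paths with probability at least $\beta$. In that case, Claim~\ref{clm:layers} increases $|M|$ by $\Omega_\eps(\mu)$. Hence $O_\eps(1)$ repetitions reach size $(1-\eps')\mu$ with probability at least $0.995$.

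Each oracle call concerns the edges of $G$ between two public vertex sets. We answer it by Theorem~\ref{thm:upper} with accuracy parameter $1$. We choose the constant $\xi$ so that all $O_\eps(1)$ calls succeed with probability at least $0.995$. \qed

\section{A Round vs Bandwidth Tradeoff}\label{sec:dist}

We now formalize Result~\ref{res:lower}.

\begin{theorem}\label{thm:lower}
Let $r,b\ge1$ be integers, let $\alpha\ge1$, and put $w:=\lceil10^7r^3b\alpha^4\rceil$. If $n\ge(2w)^{3^r}$, then no $r$-round protocol with bandwidth $b$ outputs an $\alpha$-approximate minimum vertex cover with probability at least $2/3$ on every $n$-vertex bipartite graph. The same holds for $\alpha$-approximate maximum matching.
\end{theorem}

\begin{corollary}\label{cor:tight}
Let $\eps>0$ be a constant and let $\log n\le b\le n$. With bandwidth $b$, the round complexity of $(1+\eps)$-approximate matching and of $(2+\eps)$-approximate vertex cover is $\Theta(R(n,b))$. The lower bound holds for all ratios $\alpha\le b^{O(1)}$.
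\end{corollary}

\begin{proof}
The upper bounds are Theorems~\ref{thm:upper} and~\ref{thm:eps}. For the lower bound, one round is clearly needed, and we may assume $r\le\log\log n$. Then $2w\le b^{O(1)}$, so Theorem~\ref{thm:lower} gives $3^r=\Omega(\log n/\log b)$.
\end{proof}

\subsection{A Family of Hard Distributions}

Fix $w$ as in the theorem, and let $\gamma:=1/(100\alpha)$. We define distributions $\GG_0,\GG_1,\dots,\GG_r$. An \emph{instance} of $\GG_j$ is a bipartite graph with $n_j$ vertices on each side, together with a set of disjoint left--right pairs called \textbf{leaves}. The players see only their edges and are not told the leaves.

\begin{mdframed}
\textbf{Distribution $\GG_0$.} There is one vertex on each side, so $n_0=1$. The two vertices form a leaf, and they are adjacent with probability $\gamma$.

\medskip\noindent
\textbf{Distribution $\GG_j$ for $j\ge1$.} Let $m:=n_{j-1}$, $K:=wm$, $P:=w^2m^2$ and $n_j:=(P+K-1)m$. Split each side into $P+K-1$ fixed \emph{blocks}, each a copy of $[m]$.
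\begin{enumerate}
\item Sample the \emph{outer graph} $O$ as follows. On each side, choose $K-1$ \emph{fooling blocks} uniformly at random. Pair the other blocks by a uniformly random perfect matching between the two sides. This gives $P$ \emph{special pairs}.
\item On each special pair, embed an independent instance of $\GG_{j-1}$, called a \emph{sub-instance}. The leaves of the new instance are the leaves of these sub-instances.
\item For each vertex $v$ in a special pair and each fooling block on the opposite side, draw a fresh instance of $\GG_{j-1}$. Take the neighborhood in it of the vertex with the same side and index as $v$. Join $v$ to this subset of the fooling block, and discard the rest of the fresh instance. This subset is a \emph{decoy} of $v$.
\end{enumerate}
\end{mdframed}

\subsection{Basic Properties of the Distributions}

Let $\ell_j$ be the number of leaves in $\GG_j$. Call a leaf \emph{present} if it is an edge.

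\begin{property}\label{prop:size}
We have $2n_r\le(2w)^{3^r}$ and $\ell_r\ge w^2$. At most $4r\ell_r/w$ vertices of $\GG_r$ lie in no leaf.
\end{property}

\begin{proof}
Since $n_j\le2w^2n_{j-1}^3$, induction gives $n_r\le(\sqrt2\,w)^{3^r-1}$. Each level multiplies the number of leaves by $P\ge w^2$. It multiplies $n_j/\ell_j$ by $1+(K-1)/P\le1+1/w$. So $n_r/\ell_r\le(1+1/w)^r\le1+2r/w$.
\end{proof}

\begin{property}\label{prop:edges}
The leaves are present independently, each with probability $\gamma$. Every edge that is not a leaf has an endpoint that lies in no leaf.
\end{property}

\begin{proof}
Both statements follow by induction. The sub-instances are independent, and every decoy edge has an endpoint in a fooling block.
\end{proof}

The \emph{candidates} of a block in a special pair are its partner and the $K-1$ fooling blocks on the opposite side.

\begin{property}\label{prop:hidden}
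Given $O$, a vertex in a special pair has neighbors only in the $K$ candidates of its block. Its $K$ neighborhoods are i.i.d., and their law depends only on its side and index.

Moreover, draw $O$ and a uniformly random special pair. Given one of the two blocks and its set of candidates, the partner is uniform among the candidates.
\end{property}

\begin{proof}
The first part holds because each decoy has the law of the true neighborhood. The second holds because the law of $O$ is invariant under permutations of the blocks on either side.
\end{proof}

\subsection{A Predicate on the Leaves}

In the spirit of the search predicates of~\cite{AKNS24}, we replace the two graph problems by a single task about the innermost instances.

\begin{definition}
A \emph{guessing protocol} outputs a set $Y$ of left--right pairs. Its \textbf{score} on $\GG_j$ is
\[
\score:=\E\Big[\frac1{\ell_j}\sum_{\text{leaves }e}\big(\mathbf 1[e\text{ is present}]-\gamma\big)\,\mathbf 1[e\in Y]\Big].
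\]
\end{definition}

The quantity inside the expectation lies in $[-\gamma,1-\gamma]$. Hence, changing the joint law of the instance and $Y$ by total variation distance $\theta$ changes the score by at most $\theta$.

\begin{lemma}\label{lem:reduce}
A protocol contradicting Theorem~\ref{thm:lower} yields an $r$-round guessing protocol with bandwidth $b$ and score at least $1/(1000\alpha^2)$ on $\GG_r$.
\end{lemma}

\begin{proof}
By Property~\ref{prop:size}, we can pad $\GG_r$ to $n$ vertices with isolated vertices, whose messages everyone can simulate. Write $\ell=\ell_r$. At most $4r\ell/w\le\gamma\ell/(4\alpha)$ of the original vertices lie in no leaf.

By Chebyshev's inequality, the number of present leaves lies in $[\gamma\ell/2,\,3\gamma\ell/2]$ except with probability $4/(\gamma\ell)\le1/6$. Let $\mathcal E$ be the event that this holds and the protocol succeeds. Then $\Pr(\mathcal E)\ge1/2$. On $\mathcal E$, Property~\ref{prop:edges} shows that the minimum vertex cover has size at most $2\gamma\ell$. Thus $\gamma\ell/2\le\mu(G)\le2\gamma\ell$.

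\emph{Vertex cover.} If the output $C$ has size at most $2\alpha\gamma\ell=\ell/50$, let $Y$ be the set of all pairs that meet $C$. Otherwise let $Y=\emptyset$. Since the leaves are disjoint, $Y$ never contains more than $\ell/50$ of them. On $\mathcal E$, it contains all present leaves. So the score is at least $\gamma/4-\gamma/50\ge\gamma/(10\alpha)$.

\emph{Matching.} Let $Y$ be the output $M$ if $|M|\le2\gamma\ell$, and let $Y=\emptyset$ otherwise. On $\mathcal E$, we have $Y=M$ and $|M|\ge\gamma\ell/(2\alpha)$. By Property~\ref{prop:edges}, at least $\gamma\ell/(4\alpha)$ edges of $M$ are then present leaves. So the score is at least $\gamma/(8\alpha)-2\gamma^2\ge\gamma/(10\alpha)$.

Finally, $\gamma/(10\alpha)=1/(1000\alpha^2)$.
\end{proof}

\section{Analysis of the Hard Distribution}\label{sec:analysis}

The following round elimination lemma is the main step.

\begin{lemma}\label{lem:elim}
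Let $1\le j\le r$. If a $j$-round guessing protocol with bandwidth $b$ has score $s$ on $\GG_j$, then some $(j-1)$-round guessing protocol with bandwidth $b$ has score at least $s-2\sqrt{jb/w}$ on $\GG_{j-1}$.
\end{lemma}

\subsection{The Setup for the Proof of Lemma~\ref{lem:elim}}

By averaging, we may assume that the given protocol is deterministic. Condition on the outer graph $O$, and number the special pairs $1,\dots,P$. \emph{Group $c$} consists of the $2m$ vertices of pair $c$. Let $G_c$ be its sub-instance, including the leaves, and let $Z_v$ be the list of decoys of $v$. Put
\[
X_c:=\big(G_c,\ (Z_v)_{v\in\text{group }c}\big).
\]
The variables $X_1,\dots,X_P$ are independent, and $X_c$ determines the inputs of group $c$. The $2(K-1)m$ vertices of the fooling blocks form one more group.

Write the board as $\Pi=(\Pi_1,\Pi_2,\dots)$. Each $\Pi_i$ consists of the messages of one group in one round. The rounds appear in order, and the groups have a fixed order within each round.

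All sub-instances have the same number of leaves. So $s$ is the average, over $O$ and a uniform $c$, of the score that the output earns on $G_c$. We first cut group $c$ off from the other players, and then remove its first round.

\subsection{Step 1: Isolating One Sub-Instance}

\begin{mdframed}
\textbf{A $j$-round protocol $\sigma_{O,c}$ for an instance of $\GG_{j-1}$.}
\begin{enumerate}
\item The players take the roles of group $c$, with their input as $G_c$. Each player $v$ samples $Z_v$ privately.
\item They generate $\Pi_1,\Pi_2,\dots$ in order. Messages of group $c$ are computed by the original protocol and written on the board. Every other $\Pi_i$ is sampled with public randomness from its true law given $O$ and $\Pi_{<i}$. (If the condition has probability zero, it is chosen arbitrarily.)
\item They compute the original output from $\Pi$ and restrict it to pair $c$.
\end{enumerate}
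\end{mdframed}

Let $d_{O,c}$ be the KL divergence of the true law of $(X_c,\Pi)$ given $O$ from its law in $\sigma_{O,c}$.

\begin{claim}\label{clm:step1}
For every $O$, we have $\frac1P\sum_cd_{O,c}\le2jb/w$.
\end{claim}

\begin{proof}
The two laws agree on $X_c$ and on the rule that produces the messages of group $c$. By the chain rule for divergence, and then the chain rule for information,
\begin{align*}
d_{O,c}&=\sum_{i\text{ not sent by group }c}\II(X_c;\Pi_i\mid\Pi_{<i})\\
&=\II(X_c;\Pi)-\sum_{i\text{ sent by group }c}\HH(\Pi_i\mid\Pi_{<i}).
\end{align*}
The second line uses that a message of group $c$ is a function of $X_c$ and $\Pi_{<i}$.

Since the $X_c$ are independent, Fact~\ref{fact:info} gives
\[
\sum_c\II(X_c;\Pi)\le\HH(\Pi)=\sum_i\HH(\Pi_i\mid\Pi_{<i}).
\]
When we sum $d_{O,c}$ over $c$, the terms of all special groups cancel, and only those of the fooling group remain. Therefore $\sum_cd_{O,c}\le2(K-1)m\cdot jb$. Finally, $Km/P=1/w$.
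\end{proof}

By Pinsker's inequality and concavity, the average score of $\sigma_{O,c}$ is at least $s-\sqrt{jb/w}$.

\subsection{Step 2: Eliminating the First Round}

Let $\Lambda_v$ be the first message of $v$ in $\sigma_{O,c}$, and let $\Lambda$ be the list of these messages over group $c$. Let $N_v$ be the neighborhood of $v$ in $G_c$. For fixed $O$ and $c$, the message $\Lambda_v$ is a function of $(N_v,Z_v)$. The $Z_v$ are independent of each other and of $G_c$. Let $d'_{O,c}:=\II(G_c;\Lambda)$.

\begin{claim}\label{clm:step2}
We have $\E_{O,c}\,d'_{O,c}\le2b/w$.
\end{claim}

\begin{proof}
The messages are independent given $G_c$. Hence
\[
d'_{O,c}=\HH(\Lambda)-\sum_v\HH(\Lambda_v\mid N_v)\le\sum_v\II(N_v;\Lambda_v).
\]
Fix a side and an index in $[m]$, and let $v$ be the corresponding vertex of group $c$. Condition on the block of $v$ and its set of candidates. By Property~\ref{prop:hidden}, the input of $v$ consists of i.i.d.\ neighborhoods $W_1,\dots,W_K$, one in each candidate. The message $\Lambda_v$ is a fixed function of them, whichever candidate is the partner. The partner is uniform, so the conditional average of $\II(N_v;\Lambda_v)$ is
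\[
\frac1K\sum_{k=1}^K\II(W_k;\Lambda_v)\le\frac{\HH(\Lambda_v)}K\le\frac bK
\]
by Fact~\ref{fact:info}. Summing over the $2m$ vertices gives $2mb/K=2b/w$.
\end{proof}

\begin{mdframed}
\textbf{A $(j-1)$-round protocol for $\GG_{j-1}$.}
\begin{enumerate}
\item Using public randomness, sample $O$ and $c$. Then sample $\Lambda$ from its law in $\sigma_{O,c}$, independently of the input.
\item Each player $v$ privately samples $Z_v$ from its law given $N_v$ and $\Lambda_v$. (If the condition has probability zero, it chooses $Z_v$ arbitrarily.)
\item The players run $\sigma_{O,c}$ with these decoys, treating $\Lambda$ as the first messages of group $c$. The first round now needs no communication.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Lemma~\ref{lem:elim}]
Fix $O$ and $c$. In $\sigma_{O,c}$, conditioning on $(G_c,\Lambda)$ restricts each $Z_v$ separately. So the $Z_v$ remain independent, with exactly the laws used in Step 2 of the new protocol. The two protocols therefore differ only in the joint law of $(G_c,\Lambda)$, which the new protocol replaces by the product of its marginals.

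By Pinsker's inequality, the total variation distance between the two is at most $\sqrt{d'_{O,c}/2}$. By Claim~\ref{clm:step2}, its average is at most $\sqrt{b/w}$. Together with Step 1, the new score is at least $s-\sqrt{jb/w}-\sqrt{b/w}\ge s-2\sqrt{jb/w}$.
\end{proof}

\subsection{Concluding the Proof of Theorem~\ref{thm:lower}}

A $0$-round protocol has score zero on $\GG_0$, because its output is independent of the only leaf. By Lemma~\ref{lem:elim}, every $r$-round guessing protocol with bandwidth $b$ therefore has score at most
\[
2r\sqrt{rb/w}\le\frac{2}{\sqrt{10^7}\,\alpha^2}<\frac1{1000\alpha^2}
\]
on $\GG_r$. The theorem now follows from Lemma~\ref{lem:reduce}. \qed

\appendix
\section{Background on Concentration and Information Theory}\label{app:facts}

\begin{fact}\label{fact:conc}
Let $X$ be a sum of $h$ independent random variables.
\begin{enumerate}
\item \emph{(Hoeffding.)} If each term lies in an interval of length at most $s$, then $\Pr(|X-\E X|>t)\le2e^{-2t^2/(hs^2)}$.
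\item \emph{(Chernoff.)} If the terms take values in $\{0,1\}$ and $\E X\le t$, then $\Pr(X\ge2t)\le e^{-t/3}$.
\end{enumerate}
\end{fact}

\begin{fact}[see~\cite{CT06}]\label{fact:info}
The following hold for random variables with finite ranges.
\begin{enumerate}
\item If $X_1,\dots,X_k$ are independent, then $\sum_i\II(X_i;Y)\le\II(X_1,\dots,X_k;Y)\le\HH(Y)$.
\item $\II(X;Y\mid Z)$ is the expected KL divergence of the law of $Y$ given $(X,Z)$ from the law of $Y$ given $Z$. In particular, $\II(X;Y)$ is the divergence of the joint law from the product of the marginals.
\item \emph{(Chain rule.)} The divergence $\mathbb D(\nu\,\|\,\nu')$ between two laws of a sequence is the sum, over positions, of the $\nu$-expected divergence between the two conditional laws of that position given the earlier ones.
\item \emph{(Pinsker.)} The total variation distance between $\nu$ and $\nu'$ is at most $\sqrt{\mathbb D(\nu\,\|\,\nu')/2}$.
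\end{enumerate}
\end{fact}

\end{document}
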